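# The permanent of a complex Ginibre matrix: Analytical results for its log-normal limit law

Claude

*Autonomous unpublished manuscript*

## Abstract

The permanent of an $n\times n$ matrix $A$ with independent standard complex Gaussian entries governs the output probabilities of boson sampling. Numerical work has suggested that it is asymptotically log-normal, with the same law as the determinant. We prove the first statement and disprove the second. Up to a tight error, $\log(|\operatorname{per}A|^2/n!)$ is a Gaussian variable with mean $-\frac16\log n$ and variance $\frac13\log n$. Both values are one third of those for the determinant. The proof uses a duality in commuting variables, resembling the Grassmann duality for pairs of characteristic polynomials, and applies it at fixed singular values. The permanent then factorises asymptotically into a complex Gaussian variable and an explicit function of singular values, which is controlled by a characteristic polynomial at the soft edge. The same formulas show that the permanent of a Haar unitary matrix is asymptotically complex Gaussian.

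## 1 Introduction

Among the polynomials in the entries of a random matrix, the determinant is the best understood. Let $A$ be drawn from the $n\times n$ complex Ginibre ensemble, with $\mathbb E|A_{ij}|^2=1$. Then $|\det A|^2$ is a product of independent Gamma variables [1], and consequently

$$\frac{\log(|\det A|^2/n!)+\frac12\log n}{\sqrt{\log n}}\ \Longrightarrow\ \mathcal N(0,1).\tag{1.1}$$

No such factorisation is available for the permanent,

$$\operatorname{per}A=\sum_{\pi\in S_n}\prod_{i=1}^nA_{i\pi(i)} .$$

Its law became a central question with the work of Aaronson and Arkhipov on boson sampling [2]. They showed that $|\operatorname{per}A|^2$ and $|\det A|^2$ share the mean $n!$ and the second moment $(n+1)(n!)^2$. Their numerics suggested that the two variables approach the same log-normal law. Rivin [3] tested log-normality at larger sizes, and observed that the permanent of a Haar unitary matrix appears to be Gaussian.

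What has been proved? For entries with non-zero mean there are classical limit theorems [4], but their mechanism is absent for centred entries. Tao and Vu [5] found the order $n^{(1/2+o(1))n}$ for random signs. Nezami [6] expanded all even moments of the Gaussian permanent by Howe duality. From the sixth moment on they exceed those of the determinant exponentially, so they do not reveal the typical behaviour. Koehler and Leung [7] proved the anticoncentration conjecture of [2] through a one-sided comparison with the determinant. This fixes $|\operatorname{per}A|^2/n!$ up to a power of $n$. To our knowledge, neither the correct power nor any limit law has been established.

In the present work we prove that

$$\log\frac{|\operatorname{per}A|^2}{n!}=-\frac16\log n+\sqrt{\frac{\log n}{3}}\;\xi+O_{\mathbb P}(1),\tag{1.2}$$

where $\xi$ is a real standard Gaussian and $O_{\mathbb P}(1)$ denotes a tight sequence.

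One step of our proof resembles the method of Akemann, Aygün, Kieburg and Päßler [8]. They write $k$ conjugate pairs of characteristic polynomials in terms of $k$ flavours of Grassmann variables and average over the large matrix. In the bulk, what remains is an integral over a compact group acting on the flavours. Commuting variables turn determinants into permanents, as used by Fyodorov [9]. We apply a bosonic Howe duality with one and two flavours, but average only over the singular vectors. Keeping the singular values fixed removes the rare events that dominate the moments.

Several further ideas are borrowed.

- Our finite-size expansion is a version of Nezami's [6] at fixed singular values.
- Conditioning on the spectrum parallels the comparison of the Sherrington–Kirkpatrick model with the spherical model. This goes back to Comets [10] and was used at criticality by Du and Huang [11].
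- Central limit theorems for log-determinants at the soft edge, and for critical spherical models, appear in [12, 13, 14]. We prove the version that we need, using loop equations as in [15] and Stein's method as in [16].

The article is organised as follows. Section 2 contains the exact duality, Proposition 2.1. Section 3 analyses the resulting function of the singular values at the spectral edge. The main results, Theorems 4.1 and 4.2, are stated and proved in Section 4. Open problems are collected in Section 5.

## 2 Finite-$n$ results at fixed singular values

### 2.1 Definition of the observables

Throughout, $N=n-1\ge2$. For an $N\times n$ matrix $G$ we define

$$Z(G)=\sum_{S\subset\{1,\dots,n\},\ |S|=N}|\operatorname{per}G_S|^2,$$

where $G_S$ consists of the columns in $S$. Let $G$ be formed by the first $N$ rows of $A$. Expansion along the last row gives

$$\operatorname{per}A=\zeta\sqrt{Z(G)},\tag{2.1}$$

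with $\zeta$ a standard complex Gaussian independent of $G$.

We write $\langle F\rangle$ for the average of $F(UGV)$ over independent Haar matrices $U\in\mathrm U(N)$ and $V\in\mathrm U(n)$. For Gaussian $G$, this is the conditional expectation given the singular values.

### 2.2 Commuting variables and special functions

Let $\mathcal P_k(d)$ be the space of homogeneous polynomials of degree $k$ in $d$ commuting variables. We use the Gaussian scalar product $(x^\alpha,x^{\alpha'})=\alpha!\,\delta_{\alpha\alpha'}$. This space is an irreducible representation of $\mathrm U(d)$ of dimension $(d)_k/k!$, where $(d)_k$ is the rising factorial. We abbreviate $D(d)=(d)_N/N!$.

The substitution $y_j\mapsto\sum_iG_{ij}x_i$ defines a map $\widehat G:\mathcal P_k(n)\to\mathcal P_k(N)$. The assignment $G\mapsto\widehat G$ respects products and adjoints. With $y^S=\prod_{j\in S}y_j$ we have

$$\operatorname{per}G_S=(x_1\cdots x_N,\ \widehat G\,y^S).\tag{2.2}$$

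If $t_1\ge\dots\ge t_N$ are the eigenvalues of $GG^\dagger$, the trace of $\widehat G\widehat G^\dagger$ on $\mathcal P_k(N)$ is the complete symmetric polynomial $h_k(t)$. Its generating function is an inverse characteristic polynomial,

$$\sum_{k\ge0}z^kh_k(t)=\prod_i(1-zt_i)^{-1}.$$

For Gaussian $G$, Schur orthogonality shows that all matrix elements of $\widehat G$ between unit vectors have the same second moment. This moment is $\mathbb E|G_{11}|^{2k}=k!$. Hence

$$H_k:=\mathbb E\,h_k(t)=\frac{(N)_k(n)_k}{k!}.\tag{2.3}$$

For two flavours we use Howe duality [17]. The polynomials in a $d\times2$ matrix of variables decompose as $\bigoplus_\lambda V_\lambda(d)\otimes V_\lambda(2)$, where $V_\lambda(d)$ is the irreducible representation of $\mathrm U(d)$ with highest weight $\lambda$. The part of degree $N$ in each column is therefore

$$\mathcal P_N(d)\otimes\mathcal P_N(d)=\bigoplus_{J=0}^NV_{(N+J,N-J)}(d).\tag{2.4}$$

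The $J$-th summand is paired with the zero-weight line in the spin-$J$ representation of the flavour group $\mathrm{SU}(2)$. We denote the orthogonal projector onto it by $E_J$. It is a function of the flavour Casimir operator, so it intertwines with $\widehat G\otimes\widehat G$.

The character of the $J$-th summand is the Schur polynomial

$$\chi_J=h_{N+J}h_{N-J}-h_{N+J+1}h_{N-J-1}.$$

We write $\pi_J(d)D(d)^2$ for its dimension. Finally, we need the expansion in Legendre polynomials

$$u^N=\sum_Jc_J\mathsf P_J(u),\qquad c_J=\frac{(2J+1)\,N!}{(N-J)!!\,(N+J+1)!!}.\tag{2.5}$$

Here $J$ runs over $0\le J\le N$ with $J\equiv N\pmod 2$. We indicate this range by $J\equiv N$.

### 2.3 Statement and derivation of the duality

**Proposition 2.1** (One and two flavours at fixed singular values). *Let $G\neq0$ be an $N\times n$ matrix. Put*

$$p_J=\frac{\chi_J(t)}{h_N(t)^2},\qquad\omega_J=\frac{c_J^2}{\pi_J(N)\,\pi_J(n)}.$$

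*Then*

$$\langle Z\rangle=\frac{n\,h_N(t)}{D(N)D(n)},\qquad \frac{\langle Z^2\rangle}{\langle Z\rangle^2}=\frac{n+1}{2n}\sum_{J\equiv N}\omega_J\,p_J .\tag{2.6}$$

*The numbers $p_0,\dots,p_N$ are non-negative, sum to one, and satisfy*

$$\sum_{J\equiv N}p_J\le\frac12\Big(1+\frac{t_1}{\sum_it_i}\Big).\tag{2.7}$$

The weights $\omega_J$ will turn out to be close to $4$ for moderate $J$. The ratio in (2.6) is then close to one, provided that large $J$ can be discarded.

**One flavour.** Let $Q$ be the projector onto $x_1\cdots x_N$, and let $\Pi$ be the projector onto the span of the $n$ orthonormal vectors $y^S$. By (2.2),

$$Z=\operatorname{Tr}Q\widehat G\Pi\widehat G^\dagger .$$

By Schur's lemma, the Haar averages replace $Q$ by $1/D(N)$ and $\Pi$ by $n/D(n)$. This is the first formula in (2.6).

**Two flavours.** We write $Z^2$ as the trace of the tensor square. The decomposition (2.4) is free of multiplicities. Thus Schur's lemma gives

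$$\langle Z^2\rangle=\sum_{J=0}^N\frac{a_J\,b_J\,\chi_J(t)}{\pi_J(N)\pi_J(n)\,D(N)^2D(n)^2},$$

with $a_J=\operatorname{Tr}(Q\otimes Q)E_J$ and $b_J=\operatorname{Tr}(\Pi\otimes\Pi)E_J$.

We evaluate these traces on the dual group. For $g\in\mathrm{SU}(2)$ let

$$u=\operatorname{per}g=|g_{11}|^2-|g_{12}|^2 .$$

The diagonal matrix element of $g$ on the zero-weight line of spin $J$ is $\mathsf P_J(u)$. Every vector $\psi$ in (2.4) therefore satisfies

$$(\psi,g\psi)=\sum_J\|E_J\psi\|^2\,\mathsf P_J(u).$$

For $\psi=y^S\otimes y^{S'}$ the left side factorises over the indices $j$. An index in $S\cap S'$ contributes $u$. An index in $S\setminus S'$ contributes $g_{11}$, and one in $S'\setminus S$ contributes $g_{22}$. Since $g_{11}g_{22}=(1+u)/2$, we obtain

$$\sum_Ja_J\mathsf P_J(u)=u^N,\qquad \sum_Jb_J\mathsf P_J(u)=n\,u^N+nN\,u^{N-1}\frac{1+u}2 .$$

Thus $a_J$ vanishes unless $J\equiv N$. For such $J$ we have $a_J=c_J$ and $b_J=\frac12n(n+1)c_J$. This proves the second formula in (2.6).

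**The parity bound.** Schur polynomials are non-negative at $t$, and $\sum_J\chi_J=h_N^2$ by (2.4). The exchange of the two flavours acts on the $J$-th summand as $(-1)^{N-J}$. Taking the trace against this exchange gives

$$\sum_J(-1)^{N-J}\chi_J(t)=h_N(t_1^2,\dots,t_N^2)\le t_1^Nh_N(t).$$

Together with $h_N(t)\ge t_1^{N-1}\sum_it_i$, this yields (2.7). $\square$

**Lemma 2.2** (The weights). *Let $J\equiv N$ and $d\in\{N,N+1\}$. As $N\to\infty$, we have $c_J/\pi_J(d)\to2$ uniformly in $J\le N^{7/10}$. Moreover, for all $J\equiv N$,*

$$\omega_J\le\frac{18N\,H_N^2}{H_{N+J}H_{N-J}},\qquad \frac{c_J^2}{\pi_J(d)}\le9N\,e^{-J^2/(2N+1)}.\tag{2.8}$$

**Derivation.** Define

$$T_J(y)=\frac{\Gamma(y+J)\Gamma(y-J)}{\Gamma(y)^2},\qquad \kappa_J=\frac{(N+J)!!\,(N-J-1)!!}{(N+J+1)!!\,(N-J)!!}\le1 .$$

Formula (2.5) and the hook-content formula give

$$c_J^2=\frac{(2J+1)^2\kappa_J}{(N+J+1)\,T_J(N+1)},\qquad \pi_J(d)=\frac{(2J+1)(d-1)\,T_J(d+N)}{(N+J+1)(d+N-J-1)\,T_J(N+1)}.\tag{2.9}$$

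Furthermore,

$$\log T_J(y)=\sum_{i=0}^{J-1}2\operatorname{artanh}\frac{i+1/2}{y-1/2}.$$

This is always at least $J^2/y$. For $J\le y/2$ it equals $J^2/y+O(J^2/y^2+J^4/y^3)$.

For $J\le N^{7/10}$ these errors tend to zero, and Wallis' formula gives $\kappa_J\sim1/N$. Hence

$$c_J\sim\frac{2J+1}{N}e^{-J^2/2N},\qquad\pi_J(d)\sim\frac{2J+1}{2N}e^{-J^2/2N},$$

which is the first claim.

For general $J$, (2.9) gives

$$\omega_J=\kappa_J(N+J+1)\,\frac{(2N-J-1)(2N-J)}{(N-1)N}\cdot\frac{T_J(N+1)}{T_J(2N)\,T_J(2N+1)}.$$

By (2.3), the last fraction equals $H_N^2/(H_{N+J}H_{N-J})$. The factors in front of it are at most $18N$. Similarly,

$$\frac{c_J^2}{\pi_J(d)}=\frac{(2J+1)\,\kappa_J\,(d+N-J-1)}{(d-1)\,T_J(d+N)},$$

which gives the second bound in (2.8). $\square$

## 3 Large-$n$ limits at the spectral edge

### 3.1 Scaling with $n$ and the loop equation

From now on $G$ is Gaussian. We set

$$\nu=n-\tfrac12,\qquad\eta_0=\nu^{-2/3},\qquad s_i=t_i/\nu,\qquad Y_k=h_k(t)/H_k .$$

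Thus $\mathbb EY_k=1$, and (2.6) reads $\langle Z\rangle=n!\,Y_N$. The joint density of the $s_i$ is proportional to

$$\prod_{i<j}(s_i-s_j)^2\prod_is_ie^{-\nu s_i}.$$

The following probability measure absorbs the effect of the rectangular shape:

$$\mu=\frac1\nu\Big(\sum_i\delta_{s_i}+\frac12\delta_0\Big),\qquad m(x)=\int\frac{d\mu(s)}{x-s}.$$

Its limit is the Marchenko–Pastur law $\mu_0$ on $[0,4]$, with Stieltjes transform

$$m_0(x)=\frac12\Big(1-\frac{w(x)}x\Big),\qquad w(x)=x\sqrt{1-4/x}.$$

The square root is the principal one. We put $\delta=m-m_0$ and

$$R=xm^2-xm+1=x\delta^2-w\delta .\tag{3.1}$$

Let $\operatorname{Im}x>0$, and let $f(s_1,\dots,s_N)$ be a bounded $C^1$ function with bounded gradient. Integration by parts with the vector field $s_i/(x-s_i)$ gives

$$\mathbb E\Big[\Big(\nu^2R(x)-\frac1{4x}\Big)f\Big]+\mathbb E\sum_i\frac{s_i}{x-s_i}\,\partial_if=0 .\tag{3.2}$$

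Indeed, with $r=\sum_i(x-s_i)^{-1}$ the coefficient of $f$ is $xr^2+r-\nu xr+\nu N$. Inserting $r=\nu m-1/(2x)$ gives (3.2).

**Lemma 3.1** (Resolvent near the edge). *Fix $a\ge0$ and let $x=4+(a+i)\eta$. For $\eta_0\le\eta\le1$,*

$$\mathbb E|\delta(x)|^2\le \frac{C_a}{(\nu\eta)^2}.$$

*For $a=0$ this holds for all $\eta\ge\eta_0$.*

**Derivation.** Choosing $f=\overline R$ in (3.2) gives

$$\nu^2\,\mathbb E|R|^2\le\frac{\mathbb E|R|}{4|x|}+\mathbb E\Big[|x|\,|2m-1|\int\frac{s\,d\mu(s)}{|x-s|^3}\Big].\tag{3.3}$$

Suppose first that $\eta\le1$. The integral is at most $\eta^{-2}|\operatorname{Im}(xm)|$, and $|\operatorname{Im}(xm)|\le C|2m-1|+\eta$. The identity $x(2m-1)^2=4R+x-4$ gives $|2m-1|^2\le C(|R|+\eta)$. Therefore

$$\mathbb E|R|^2\le C\,\frac{\mathbb E|R|+\eta}{(\nu\eta)^2}.$$

Since $(\nu\eta)^{-2}\le\eta$, it follows that $\mathbb E|R|^2\le C\eta/(\nu\eta)^2$.

If $\eta\ge1$ and $a=0$, we use $|2m-1|\le3$ and $\mathbb E\int s\,d\mu\le1$ in (3.3). This gives $\mathbb E|R|^2\le C/(\nu\eta)^2$.

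It remains to pass from $R$ to $\delta$. We have $\operatorname{Im}\big((w/x)^2\big)=4\eta/|x|^2$, and hence

$$\operatorname{Im}(w/x)\ge\frac{2\eta}{|x||w|}.$$

As $\operatorname{Im}m<0$, we also have $\operatorname{Im}(\delta-w/x)\le-\frac12\operatorname{Im}(w/x)$. Thus (3.1) implies $|\delta|\le|R||w|/\eta$. The claim follows because $|w|\le C\max(\sqrt\eta,\eta)$. $\square$

### 3.2 Edge limit of the characteristic polynomial

Let $x_0=4+i\eta_0$ and

$$L=\nu\int\log|x_0-s|\;d(\mu-\mu_0)(s).$$

**Proposition 3.2** (Gaussian fluctuations). *Let $v=\frac13\log n$. On an extension of the probability space there is a standard Gaussian $\xi$ such that*

$$\mathbb E|L+\sqrt v\,\xi|\le C,$$

*with $C$ independent of $n$.*

**The Stein identity.** All contour integrals below run along $x=4+i\eta$, from $\eta=\eta_0$ to $\infty$. On this ray $|w|\ge\max(2\sqrt\eta,\eta)$. We have

$$L=-\operatorname{Re}\int\nu\,\delta(x)\,dx .$$

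Expectation and integration may be interchanged, because $|\delta|\le\eta^{-2}\int s\,d(\mu+\mu_0)$.

Let $g$ be a $C^1$ function with $g$ and $g'$ bounded. We insert $\delta=(x\delta^2-R)/w$ and apply (3.2) with $f=g(L)$. Since $\partial_iL=-\operatorname{Re}(x_0-s_i)^{-1}$, the result is

$$\mathbb E[Lg(L)]=\operatorname{Re}\int\frac{\mathbb E[g'(L)\Phi(x)]}{w}\,dx-\operatorname{Re}\int\mathbb E\Big[\Big(\nu x\delta^2-\frac1{4\nu x}\Big)g(L)\Big]\frac{dx}w,\tag{3.4}$$

where

$$\Phi(x)=\int\frac{s}{x-s}\operatorname{Re}\frac1{x_0-s}\,d\mu(s).$$

By Lemma 3.1 and $\nu\eta_0^{3/2}=1$, the second integral in (3.4) is $O(\|g\|_\infty)$.

**The variance.** For $\eta\le2\eta_0$ we have $|\Phi|\le|\operatorname{Im}(x_0m(x_0))|/\eta_0$. Lemma 3.1 then gives $\mathbb E|\Phi|\le C\eta_0^{-1/2}$. This part of the first integral in (3.4) is therefore $O(\|g'\|_\infty)$.

For $\eta\ge2\eta_0$ we use

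$$\Phi(x)=\frac12\sum_{y\in\{x_0,\bar x_0\}}\frac{y\,m(y)-x\,m(x)}{x-y}.$$

Let $\Phi_0$ be the same expression with $m_0$ in place of $m$. Lemma 3.1 yields

$$\mathbb E|\Phi-\Phi_0|\le\frac C{\nu\eta_0\,\eta}.$$

The integral of this bound against $d\eta/|w|$ is $O(1)$.

The deterministic part is

$$\Phi_0(x)=-\frac12+\frac14\sum_{y\in\{x_0,\bar x_0\}}\frac{w(x)-w(y)}{x-y}.$$

For $2\eta_0\le\eta\le1$ this gives

$$\frac{\Phi_0}w=\frac{1+O(\sqrt{\eta_0/\eta})}{2i\eta}+O(\eta^{-1/2}).$$

For $\eta\ge1$ we have $|\Phi_0|\le\eta^{-1}\int s(4-s)^{-1}d\mu_0\le C/\eta$. Altogether,

$$\operatorname{Re}\int_{\eta\ge2\eta_0}\frac{\Phi_0}w\,dx=\frac12\log\frac1{\eta_0}+O(1)=v+O(1).$$

We have shown that

$$\big|\mathbb E[Lg(L)-v\,g'(L)]\big|\le C\big(\|g\|_\infty+\|g'\|_\infty\big).\tag{3.5}$$

**The coupling.** Let $\varphi$ be $1$-Lipschitz. Stein's equation

$$v\,g'(y)-y\,g(y)=\varphi(y)-\mathbb E\varphi(\sqrt v\,\xi)$$

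has a $C^1$ solution with $\|g\|_\infty\le2$ and $\|g'\|_\infty\le v^{-1/2}$ [18, Lemma 2.4, rescaled]. By (3.5), the Wasserstein distance between $L$ and $\mathcal N(0,v)$ is bounded. Kantorovich–Rubinstein duality provides the coupling, in which we are free to change the sign of $\xi$. $\square$

### 3.3 Edge limit of the complete symmetric polynomials

The saddle point that extracts $h_N$ from its generating function lies at the spectral edge. This is the origin of the exponents in (1.2).

**Proposition 3.3.** *There is $c>0$ with the following property. For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $n$ and with probability at least $1-\varepsilon$,*

$$\Big|\log Y_N+L+\frac16\log n\Big|\le C_\varepsilon,\tag{3.6}$$

$$Y_{N+J}\le e^{-cN^{1/10}}\,Y_N\qquad\text{for all }N^{7/10}\le J\le N.\tag{3.7}$$

**The good event.** For a square $n\times n$ complex Gaussian matrix, $n^{2/3}(t_1/n-4)$ converges in law to a rescaled Tracy–Widom variable [19]. The norm of $G$ lies between the norms of its left $N\times N$ block and of $A$. Hence $(s_1-4)/\eta_0$ is tight.

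For a constant $B\ge25$ put

$$\eta=B\eta_0,\qquad x_*=4+169\eta,\qquad z=x_*+i\eta .$$

We work on the event

$$|s_1-4|\le\eta,\qquad|\delta(z)|\le\sqrt\eta,\qquad|\delta(x_0)|\le\sqrt\eta .$$

By Lemma 3.1 and Chebyshev's inequality, its probability is at least $1-\varepsilon$ once $B$ is large enough. We fix such a $B$ and take $n$ large.

**A sum of geometric variables.** Fix $s$ in this event. Let $K=K_1+\dots+K_N$, where the $K_i$ are independent and

$$\mathrm{Pr}(K_i=j)=(1-s_i/x_*)(s_i/x_*)^j,\qquad j\ge0 .$$

Then

$$h_k(s)=\frac{x_*^{\,k+N}}{\prod_i(x_*-s_i)}\,\mathrm{Pr}(K=k).\tag{3.8}$$

We claim that

$$\mathrm{Pr}(K=k)\le C_B\,n^{-2/3}\ \text{ for all }k,\qquad\mathrm{Pr}(K=N)\ge c_B\,n^{-2/3}.\tag{3.9}$$

Put $\theta=s_1/x_*$, so that $1-\theta\le43\eta$. Conditioning on $K_2,\dots,K_N$ gives $\mathrm{Pr}(K=k)\le1-\theta$. This is the upper bound.

For the lower bound let $\Psi(x)=\int s(x-s)^{-1}d\mu=xm(x)-1$. On our event,

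$$\big|\Psi(z)-1+\sqrt\eta\,\sqrt{169+i}\big|\le5\sqrt\eta .$$

Taking real and imaginary parts gives

$$8\sqrt\eta\le1-\operatorname{Re}\Psi(z)\le19\sqrt\eta,\qquad\eta\int\frac{s\,d\mu}{|z-s|^2}\le6\sqrt\eta .$$

Since $x_*-s\ge\eta$ on the support of $\mu$, we deduce

$$0\le\Psi(x_*)-\operatorname{Re}\Psi(z)\le6\sqrt\eta,\qquad\int\frac{s\,d\mu}{(x_*-s)^2}\le\frac{12}{\sqrt\eta}.$$

The mean of $K$ is $\nu\Psi(x_*)$, so it lies in $[N-19\nu\sqrt\eta,\ N-\nu\sqrt\eta]$. Its variance is

$$\nu x_*\int\frac{s\,d\mu}{(x_*-s)^2}\le\frac{60\nu}{\sqrt\eta}\le\frac12(\nu\sqrt\eta)^2,$$

where we used $\nu\eta^{3/2}=B^{3/2}\ge125$. By Chebyshev's inequality, $K\in[N-20\nu\sqrt\eta,\,N]$ with probability at least $1/2$.

The geometric law of $K_1$ implies $\mathrm{Pr}(K=k+1)\ge\theta\,\mathrm{Pr}(K=k)$. Therefore

$$\mathrm{Pr}(K=N)\ge\frac{\theta^{20\nu\sqrt\eta}}{2(20\nu\sqrt\eta+1)}\ge c_B\,n^{-2/3},$$

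and (3.9) is proved.

**Derivation of (3.6).** For $y$ on the segment from $x_0$ to $x_*$ and $s\le4+\eta$, we have $|y-s|\ge\eta_0/2$. Hence $|y-s|\ge c_B|x_0-s|$. On our event we also have $m(x_0)=\frac12+O(\sqrt\eta)$, so that

$$\nu\eta^2\int\frac{d\mu}{|x_0-s|^2}=\frac{\nu\eta^2\,|\operatorname{Im}m(x_0)|}{\eta_0}=O_B(1).$$

Taylor's formula along the segment now gives

$$\sum_i\log(x_*-s_i)=\nu\int\log|x_0-s|\,d\mu+\frac\nu2(x_*-4)+O_B(1).$$

For $x\ge4$, differentiation and the behaviour at infinity show that

$$\int\log(x-s)\,d\mu_0=\log\frac{1-m_0}{m_0}+\frac{m_0}{1-m_0}.$$

This equals $1$ at $x=4$. Along the vertical segment from $4$ to $x_0$ we have $m_0=\frac12+O(\sqrt{\eta_0})$. Consequently $\nu\int\log|x_0-s|\,d\mu_0=\nu+O(1)$.

We insert these expansions and (3.9) into (3.8). The terms linear in $x_*-4$ cancel, leaving

$$\log h_N(s)=N\log\frac{16}e-L-\frac23\log n+O_B(1).$$

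On the other hand, $H_N=N!\binom{2N-1}N\binom{2N}N$, and Stirling's formula gives

$$\log\frac{H_N}{\nu^N}=N\log\frac{16}e-\frac12\log n+O(1).$$

The difference of the last two equations is (3.6).

**Derivation of (3.7).** By (3.8) and (3.9), $h_{N+J}(s)\le C_B\,x_*^J\,h_N(s)$. For $0\le j\le N$, (2.3) gives

$$\frac{H_{N+j+1}}{\nu H_{N+j}}=\frac{(2N+j)(2N+j+1)}{\nu(N+j+1)}\ge4\Big(1+\frac{j^2}{8N^2}\Big)\Big(1-\frac1N\Big)^2 .$$

Hence, with an absolute constant $c'>0$,

$$\frac{Y_{N+J}}{Y_N}\le C_B\exp\big(C_BJN^{-2/3}-c'J^3N^{-2}\big).$$

For $J\ge N^{7/10}$ the negative term dominates, and $J^3N^{-2}\ge N^{1/10}$. $\square$

## 4 Limit laws for the permanent

### 4.1 Complex Ginibre matrices

**Theorem 4.1** (Log-normal law). *Let $A$ be an $n\times n$ matrix of independent standard complex Gaussian variables.*

*(i) With $Y_N$ the function of the singular values of the first $n-1$ rows defined in Section 3.1,*

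$$\operatorname{per}A=\zeta\sqrt{n!\,Y_N\,X_n}.$$

*Here $\zeta$ is a standard complex Gaussian independent of these rows, and $X_n\to1$ in probability.*

*(ii) There is a coupling with a real standard Gaussian $\xi$ for which (1.2) holds. In particular,*

$$\frac{\log(|\operatorname{per}A|^2/n!)+\frac16\log n}{\sqrt{\frac13\log n}}\ \Longrightarrow\ \mathcal N(0,1).$$

The typical size of the permanent is thus $\sqrt{n!}\,n^{-1/12+o(1)}$. By (1.1), that of the determinant is $\sqrt{n!}\,n^{-1/4+o(1)}$. The threshold $n^{-1/3}n!$ separates the two squared moduli. The total variation distance between their laws therefore tends to one, although their first two moments coincide.

The theorem also limits possible anticoncentration estimates. A bound

$$\mathbb P\big(|\operatorname{per}A|^2\le\varepsilon\,n!\big)\le Cn^a\varepsilon,$$

valid for all $n$ and $\varepsilon$, requires $a\ge1/6$. The theorem does not itself give such a bound at polynomially small probabilities, so it complements [7].

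**Derivation of (i).** Put $X_n=Z/\langle Z\rangle=Z/(n!\,Y_N)$. The factorisation is then (2.1). Given the singular values, $X_n$ has mean one, and its second moment is given by (2.6). We split the sum there at $J=N^{7/10}$.

For $J\le N^{7/10}$, Lemma 2.2 gives $\omega_J=4+o(1)$ uniformly. The ratio $s_1/\sum_is_i$ tends to zero in probability, because $s_1\to4$ and $\sum_is_i/N\to1$. By (2.7), this part of the sum is at most $2+o(1)$ in probability.

For the remaining terms we use $\chi_J\le h_{N+J}h_{N-J}$ and (2.8). On the event of Proposition 3.3,

$$\sum_{J>N^{7/10},\ J\equiv N}\omega_Jp_J\le18N\sum_{N^{7/10}<J\le N}\frac{Y_{N+J}Y_{N-J}}{Y_N^2}\le\frac{18N\,e^{-cN^{1/10}}}{Y_N}\sum_{k=0}^NY_k .$$

By Markov's inequality, $\sum_kY_k\le N^2$ with probability tending to one. By Propositions 3.2 and 3.3, also $Y_N\ge1/n$ with probability tending to one. As $\varepsilon$ is arbitrary, these terms tend to zero in probability.

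The prefactor in (2.6) tends to $1/2$. Thus the conditional variance of $X_n$ tends to zero in probability, and $X_n\to1$ in probability.

**Derivation of (ii).** By (i),

$$\log\frac{|\operatorname{per}A|^2}{n!}=\log Y_N+\log X_n+\log|\zeta|^2 .$$

The last two terms are tight. Equation (3.6) and Proposition 3.2 give

$$\log Y_N=-\frac16\log n+\sqrt{\frac{\log n}3}\;\xi+O_{\mathbb P}(1).\qquad\square$$

### 4.2 Haar unitary matrices

In Theorem 4.1, the diverging fluctuations come entirely from the singular values. They should disappear when the singular values are frozen. The next result confirms this, and proves the observation of [3].

**Theorem 4.2** (Gaussian law). *Let $U$ be Haar distributed on $\mathrm U(n)$. Then $\binom{2n-1}{n}^{1/2}\operatorname{per}U$ converges in law to a standard complex Gaussian.*

We follow Meckes' approach to eigenfunctions of the Laplacian [20]. Let $\partial_a$ be the derivatives along a basis of $\mathfrak u(n)$ that is orthonormal for the Hilbert–Schmidt product, and put $\Delta=\sum_a\partial_a^2$. On matrix elements of $V_\lambda(n)$, the operator $-\Delta$ acts as the scalar

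$$\sum_i\lambda_i(\lambda_i+n+1-2i).$$

The function $f=\operatorname{per}U$ is a matrix element of $\mathcal P_n(n)$ between unit vectors. Hence

$$\sigma^2:=\mathbb E|f|^2=\binom{2n-1}n^{-1},\qquad-\Delta f=\Lambda f,\qquad\Lambda=n(2n-1).$$

**The modulus of the gradient.** Since $U$ is unitary,

$$\sum_a|\partial_af|^2=\sum_{i,j}\Big|\frac{\partial f}{\partial U_{ij}}\Big|^2=\sum_{i=1}^nZ(U^{(i)}),$$

where $U^{(i)}$ is $U$ without its $i$-th row. Proposition 2.1 applies to $U^{(i)}$ with $t=(1,\dots,1)$. In this case $p_J=\pi_J(N)$, so $\omega_Jp_J=c_J^2/\pi_J(n)$.

By (2.7) and Lemma 2.2, the sum in (2.6) is at most $2+o(1)$. Thus $Z(U^{(i)})/\mathbb EZ(U^{(i)})\to1$ in $L^2$. The mean of $\sum_a|\partial_af|^2$ is $\Lambda\sigma^2$, and therefore

$$\frac1{\Lambda\sigma^2}\sum_a|\partial_af|^2\to1\quad\text{in }L^2.\tag{4.1}$$

**The square of the gradient.** We use (2.4), (2.5) and Lemma 2.2 with $N$ replaced by $n$, and with $d=n$. Then $f^2=\sum_{J\equiv n}f_J$, where the $f_J$ are orthogonal and satisfy

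$$\mathbb E|f_J|^2=\sigma^4\frac{c_J^2}{\pi_J(n)},\qquad-\Delta f_J=\big(2\Lambda+2J(J+1)-2n\big)f_J .$$

From $\sum_a(\partial_af)^2=\frac12\Delta(f^2)-f\Delta f$ we obtain

$$\mathbb E\Big|\sum_a(\partial_af)^2\Big|^2=\sigma^4\sum_{J\equiv n}\big(J(J+1)-n\big)^2\frac{c_J^2}{\pi_J(n)}=O(n^{14/5}\sigma^4)=o(\Lambda^2\sigma^4).\tag{4.2}$$

Here we used $c_J^2/\pi_J(n)\le3c_J$ for $J\le n^{7/10}$, the identity $\sum_Jc_J=1$, and (2.8) for larger $J$.

**The limit.** Put $W=\sqrt2\operatorname{Re}f/\sigma$. Then

$$\sum_a(\partial_aW)^2=\frac1{\sigma^2}\Big(\sum_a|\partial_af|^2+\operatorname{Re}\sum_a(\partial_af)^2\Big).$$

By (4.1) and (4.2), this quantity divided by $\Lambda$ tends to one in $L^2$. Integration by parts on the group gives

$$\mathbb E[Wg(W)]=\frac1\Lambda\mathbb E\Big[g'(W)\sum_a(\partial_aW)^2\Big]=\mathbb E\,g'(W)+o(1)\,\|g'\|_\infty .$$

Stein's equation then shows that $W\Rightarrow\mathcal N(0,1)$. The law of $f$ is invariant under multiplication by phases, so the Cramér–Wold theorem completes the proof. $\square$

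## 5 Conclusions and open problems

We have determined the limit law of the permanent of a complex Ginibre matrix. At fixed singular values, the duality with two commuting flavours reduces the fourth moment to the function $(\operatorname{per}g)^N$ on $\mathrm{SU}(2)$. It shows that the permanent is asymptotically a Gaussian variable with an explicit random variance. That variance is a coefficient of an inverse characteristic polynomial, and its saddle point lies at the soft edge. This produces the mean $-\frac16\log n$ and the variance $\frac13\log n$ in Theorem 4.1.

Our proofs use unitary invariance in an essential way. It remains open whether (1.2) holds for other complex entry distributions, and what replaces it for real Gaussian or random sign matrices. The complex symmetric ensemble of [8] leads to the corresponding question for the hafnian, which is relevant to Gaussian boson sampling. Finally, Theorems 4.1 and 4.2 describe the two extreme cases of an $n\times n$ block of a Haar unitary matrix of size $M$, namely $M=\infty$ and $M=n$. The crossover between them has yet to be determined.

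## References

The preprints [3], [7] and [11] are cited from memory and for credit only. No proof above depends on them.

[1] N. R. Goodman, The distribution of the determinant of a complex Wishart distributed matrix, Ann. Math. Statist. 34 (1963).

[2] S. Aaronson and A. Arkhipov, The computational complexity of linear optics, Theory Comput. 9 (2013).

[3] I. Rivin, Permanents of matrix ensembles: computation, distribution, and geometry, preprint (2026).

[4] G. Rempała and J. Wesołowski, *Symmetric Functionals on Random Matrices and Random Matchings Problems*, Springer (2008).

[5] T. Tao and V. Vu, On the permanent of random Bernoulli matrices, Adv. Math. 220 (2009).

[6] S. Nezami, Permanent of random matrices from representation theory: moments, numerics, concentration, and comments on hardness of boson-sampling, arXiv:2104.06423.

[7] F. Koehler and P. K. Leung, Anticoncentration of the permanent in Ginibre ensembles, preprint (2026).

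[8] G. Akemann, N. Aygün, M. Kieburg and P. Päßler, Complex symmetric, self-dual, and Ginibre random matrices: Analytical results for three classes of bulk and edge statistics, arXiv:2410.21032.

[9] Y. V. Fyodorov, On permanental polynomials of certain random matrices, Int. Math. Res. Not. (2006).

[10] F. Comets, A spherical bound for the Sherrington–Kirkpatrick model, Astérisque 236 (1996).

[11] H. Du and B. Huang, preprints on the Sherrington–Kirkpatrick model at critical temperature (2026).

[12] B. Landon, Free energy fluctuations of the two-spin spherical SK model at critical temperature, J. Math. Phys. 63 (2022).

[13] I. M. Johnstone, Y. Klochkov, A. Onatski and D. Pavlyshyn, An edge CLT for the log determinant of Wigner ensembles, arXiv:2011.13723.

[14] E. Collins-Woodfin and H. G. Le, An edge CLT for the log determinant of Laguerre beta ensembles, arXiv:2209.03271.

[15] P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for β-ensembles, Commun. Math. Phys. 390 (2022).

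[16] G. Lambert, M. Ledoux and C. Webb, Quantitative normal approximation of linear statistics of β-ensembles, Ann. Probab. 47 (2019).

[17] R. Howe, Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond, Israel Math. Conf. Proc. 8 (1995).

[18] L. H. Y. Chen, L. Goldstein and Q.-M. Shao, *Normal Approximation by Stein's Method*, Springer (2011).

[19] K. Johansson, Shape fluctuations and random matrices, Commun. Math. Phys. 209 (2000).

[20] E. Meckes, On the approximate normality of eigenfunctions of the Laplacian, Trans. Amer. Math. Soc. 361 (2009).
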